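\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cut}{\mathcal{C}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tx}{\tilde{x}}
\newcommand{\tf}{\tilde{f}}
\newcommand{\tnu}{\tilde{\nu}}
\newcommand{\Ca}{C^{0,\alpha}}

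\begin{document}

\title{Typical periodic optimisation for multimodal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the maximising measures of H\"older potentials for multimodal interval maps, with or without holes. For a generic potential, we show that either a single periodic orbit is stably maximising, or every ergodic maximising measure has zero entropy and is a statistical limit of one of finitely many distinguished orbits. We deduce the typical periodic optimisation conjecture, in its topological form, for Collet--Eckmann maps, with no assumption on the recurrence of their critical points. In particular it holds for Lebesgue almost every quadratic map, in the H\"older, Lipschitz and $C^1$ topologies. Finally, we show that it fails in the H\"older and Lipschitz topologies for the Feigenbaum map.
\end{abstract}

\maketitle

\section{Introduction}
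\label{sec:intro}

Given a map $f$ and a potential $\phi$, ergodic optimisation asks which invariant probability measures give $\phi$ its largest average. These maximising measures are the ground states of thermodynamic formalism; see \cite{Jen} for a survey. On the basis of numerical experiments, Hunt and Ott \cite{HunOtt} conjectured that for a typical chaotic system and a typical regular potential, the maximum is attained on a periodic orbit. Yuan and Hunt \cite{YuaHun} formulated a topological version for uniformly hyperbolic systems. Its conclusion, that an open and dense set of potentials have periodic maximising measures, is now called \emph{typical periodic optimisation} (TPO).

For expanding maps and Lipschitz potentials, TPO was proved by Contreras \cite{Con}, building on work of Bressaud and Quas \cite{BreQua} and Morris \cite{Mor}. It has since been obtained for uniformly hyperbolic systems and $C^1$ potentials \cite{HLMXZ}, for expanding Thurston maps, which are postcritically finite \cite{LiZha}, for many $\beta$-transformations \cite{HHJL1}, and for large classes of subshifts \cite{HJXZ}. Smoother potentials and probabilistic notions of typicality are studied in \cite{GSZ, HKL}. For smooth interval maps, Hao, Huang, Jenkinson and Li \cite{HHJL2} obtain periodic maximising measures for an open and dense set of \emph{pairs} $(f,\phi)$. Their argument perturbs $f$ to a hyperbolic map, so it does not apply to a given stochastic map, although such maps have positive measure in the quadratic family.

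Our aim here is to prove TPO for these nonuniformly hyperbolic maps. We show that it holds for Collet--Eckmann multimodal maps (Theorems~\ref{thm:CE} and \ref{thm:TCE}), and hence for almost every quadratic map (Corollary~\ref{cor:quadratic}). It does not hold for every quadratic map (Proposition~\ref{prop:feig}). We know of no earlier result of this kind for a Collet--Eckmann map with a recurrent critical point. Behind these statements is a dichotomy which needs no growth condition and allows the orbits to be constrained to avoid an arbitrary hole (Theorem~\ref{thm:main}). Its closest relative is the structure theory of \cite{HJXZ} for subshifts, where the obstruction to TPO is confined to the Markov boundary.

The proof has two steps. The first uses a Hofbauer extension. When there is a hole, we make additional cuts at its boundary, following the work of Demers and Todd \cite{DemTod} on escape rates. Since the complexity of the extension is controlled by the number of cuts and not by their position, no slow recurrence condition is needed. We use this to show that an invariant measure either has contracting inverse branches which avoid the hole, or is traced out by the orbit of a cut point.

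The inverse branches obtained in this way have a definite size only at certain good times. This is not enough for the method of \cite{Con, HLMXZ}, which relies on a regular sub-action and on splitting a periodic pseudo-orbit at \emph{any} of its close returns. Our second step replaces that method. We perturb the potential once, by maximising its average minus a small multiple of an interaction energy. The new maximising measure $\nu$ then beats every other invariant measure by at least a multiple of a squared Hilbert distance. So if a good orbit segment of length $T$ nearly closes up, the resulting periodic measure is so close to $\nu$ that the $\nu$-measures of short intervals must be near multiples of $1/T$. We show that this is impossible unless $\nu$ is itself periodic.

Section~\ref{sec:setup} introduces our maps, holes and potentials, and Section~\ref{sec:results} contains the results and the counterexample. The extensions are constructed in Section~\ref{sec:extensions}. In Section~\ref{sec:energy} we make the perturbation and derive the constraint on the measures of intervals, which we use in Section~\ref{sec:periodic} to complete the proofs.


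\section{Setup}
\label{sec:setup}

\subsection{Dynamics}

Let $I=[0,1]$. We write $\F$ for the class of Lipschitz maps $f:I\to I$ for which there is a finite set $\Crit\subset(0,1)$ such that, on each component of $(0,1)\setminus\Crit$,
\begin{itemize}
\item $f$ is $C^3$ and $Df\neq0$;
\item the Schwarzian derivative $\frac{D^3f}{Df}-\frac32\big(\frac{D^2f}{Df}\big)^2$ is nonpositive.
\end{itemize}
This class contains the quadratic maps and the tent maps. We assume neither transitivity nor non-flatness of the critical points. Throughout, $L\ge2$ is a Lipschitz constant for $f$, and a \emph{lap} is a maximal interval of injectivity.

Every invariant measure is supported on the interval $J=\bigcap_{n\ge0}f^n(I)$. Since $f(J)=J$, each endpoint of $J$ is the image of an endpoint of $J$ or of a turning point. Hence
\begin{equation}
\label{eq:ends}
\text{each point of $\partial J$ is periodic or lies on the forward orbit of a point of $\Crit$.}
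\end{equation}

For $x\in I$, let $V(x)$ be the set of weak$^*$ limit points of $\frac1n\sum_{j=0}^{n-1}\delta_{f^j(x)}$. For a periodic orbit $O$, let $\mu_O$ be the invariant probability measure on $O$; we call such measures \emph{periodic}. An ergodic measure $\nu$ is either periodic or non-atomic. We write $h(\nu)$ for its entropy and, in the non-atomic case, $\lambda(\nu)=\int\log|Df|\,d\nu\in[-\infty,\infty)$ for its Lyapunov exponent.

If $f$ is $C^2$, a point $c\in\Crit$ satisfies the \emph{Collet--Eckmann condition} if
\begin{equation}
\tag{CE}
\liminf_{n\to\infty}\frac1n\log|Df^n(f^k(c))|>0\quad\text{for some }k\ge1 .
\end{equation}

\subsection{Holes and cut points}

A \emph{hole} is a finite union $H$ of relatively open subintervals of $I$ whose \emph{survivor set}
\[
X=\{x\in I: f^n(x)\notin H\text{ for all }n\ge0\}
\]
is nonempty. We allow $H=\emptyset$, which is the classical case, and this is understood when no hole is mentioned. Let $\M$ be the compact convex set of invariant probability measures on $X$. The set of \emph{cut points} is
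\[
\cut=\Crit\cup\partial H\cup\partial J ,
\]
where $\partial H$ is the boundary of $H$ in $I$.

\subsection{Potentials and maximising measures}

For $\alpha\in(0,1]$, let $\Ca$ be the Banach space of $\alpha$-H\"older functions on $I$, with norm $\|\phi\|_\alpha=|\phi|_\infty+|\phi|_\alpha$, where $|\phi|_\alpha$ is the H\"older constant. Thus $C^{0,1}$ is the space of Lipschitz functions. We write $S_n\phi=\sum_{j=0}^{n-1}\phi\circ f^j$.

A measure $\nu\in\M$ is \emph{maximising} for $\phi$ if $\int\phi\,d\nu\ge\int\phi\,d\mu$ for all $\mu\in\M$. Every continuous $\phi$ has an ergodic maximising measure.

\begin{definition}
Let $\mathcal B$ be $\Ca$ or $C^1$. A potential $\phi\in\mathcal B$ is \emph{locked} if there is a periodic orbit $O\subset X$ such that $\mu_O$ is the unique maximising measure of every potential in a neighbourhood of $\phi$. We say that \emph{TPO holds in $\mathcal B$} if the locked potentials, which form an open set, are dense.
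\end{definition}


\section{Results}
\label{sec:results}

\subsection{General maps, general holes}

Our first result identifies the only possible obstruction to TPO.

\begin{definition}
An ergodic measure $\nu\in\M$ is \emph{exceptional} if it is non-atomic, $h(\nu)=0$, and $\nu\in V(c)$ for some $c\in\cut\cap X$.
\end{definition}

\begin{theorem}
\label{thm:main}
Let $f\in\F$, let $H$ be a hole and let $\alpha\in(0,1]$. There is a residual set $\mathcal R\subset\Ca$ with the following property. If $\phi\in\mathcal R$ is not locked and $\nu$ is an ergodic maximising measure for $\phi$, then:
\begin{enumerate}
\item[(a)] $\nu$ is exceptional;
\item[(b)] if $f$ is $C^2$ and $\lambda(\nu)>0$, then $\nu\in V(z)$ for some $z\in\partial H\cap X$.
\end{enumerate}
\end{theorem}

The proof is completed in Section~\ref{ssec:main proof}. Call a point $x$ \emph{tame} if its orbit enters $H$, or converges to a periodic orbit, or equidistributes with respect to a measure of positive entropy. If $x\in X$ is tame, then $V(x)$ contains no exceptional measure, so we have the following.

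\begin{corollary}
\label{cor:tame}
If $f\in\F$ and every cut point is tame, then TPO holds in $\Ca$ for all $\alpha\in(0,1]$.
\end{corollary}

\begin{remark}
For almost every $s\in[\sqrt2,2]$, the turning point of the tent map $x\mapsto s\min\{x,1-x\}$ equidistributes with respect to the absolutely continuous invariant measure \cite{Bru}, which has entropy $\log s$. By \eqref{eq:ends} and Corollary~\ref{cor:tame}, TPO holds in $\Ca$ for these maps.
\end{remark}

\subsection{Collet--Eckmann maps}

For smooth maps, growth of the derivative can replace any assumption on the distribution of a critical orbit.

\begin{theorem}
\label{thm:CE}
Let $f\in\F$ be $C^2$, and suppose that each $c\in\Crit$ satisfies \textup{(CE)} or is tame. Let $H$ be empty, or more generally a hole whose boundary points are tame.
\begin{enumerate}
\item[(a)] TPO holds in $\Ca$ for all $\alpha\in(0,1]$.
\item[(b)] If no periodic orbit has multiplier $\pm1$, then TPO also holds in $C^1$.
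\end{enumerate}
\end{theorem}

Part (b) is deduced from part (a) in Section~\ref{ssec:C1}. Part (a) follows quickly from Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:CE}(a)]
Suppose that $\phi\in\mathcal R$ is not locked, and let $\nu$ be an ergodic maximising measure. Then $\nu$ is exceptional, and it does not belong to $V(z)$ for any $z\in\partial H\cap X$. By Theorem~\ref{thm:main}(b), $\lambda(\nu)\le0$.

We claim that $\nu\in V(c)$ for some $c\in\Crit$ satisfying (CE). If $H=\emptyset$, this is immediate from \eqref{eq:ends}. In general, the proof of Theorem~\ref{thm:main} gives $\nu\in V(c)$ with $c\in(\Crit\cup\partial H)\cap X$ (see Proposition~\ref{prop:hofbauer}). This point is not tame, so it belongs to $\Crit$ and satisfies (CE).

With $k$ as in (CE), $\nu$ is the limit of the empirical measures of $f^k(c)$ along a sequence $n_i\to\infty$. Since $\log|Df|$ is upper semicontinuous,
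\[
\lambda(\nu)\ge\limsup_{i\to\infty}\frac1{n_i}\log|Df^{n_i}(f^k(c))|>0,
\]
a contradiction. So every $\phi\in\mathcal R$ is locked.
\end{proof}

Avila and Moreira \cite{AviMor} proved that almost every quadratic map either has an attracting periodic orbit, which attracts the critical point, or satisfies (CE). Only countably many quadratic maps have a periodic orbit with multiplier $\pm1$. This gives our main application.

\begin{corollary}
\label{cor:quadratic}
For Lebesgue almost every $a\in(0,4]$, TPO holds for $f_a(x)=ax(1-x)$ in $C^1$ and in $\Ca$ for all $\alpha\in(0,1]$.
\end{corollary}

When positivity of the Lyapunov exponents is known in advance, neither the Schwarzian derivative nor the Hofbauer extension is needed.

\begin{theorem}
\label{thm:TCE}
Let $f:I\to I$ be a $C^2$ map with finitely many critical points, all of whose non-atomic ergodic measures have positive Lyapunov exponent. Then conclusions \textup{(a)} and \textup{(b)} of Theorem~\ref{thm:CE} hold with $H=\emptyset$.
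\end{theorem}

By \cite{Riv}, this applies to topologically exact smooth maps with non-flat critical points which satisfy the topological Collet--Eckmann condition.

\subsection{An example where periodic optimisation fails}
\label{ssec:example}

The second alternative in Theorem~\ref{thm:main} does occur, and `almost every' cannot be replaced by `every' in Corollary~\ref{cor:quadratic}.

\begin{proposition}
\label{prop:feig}
Let $f$ be the quadratic map at the limit of the period doubling cascade, and let $\alpha\in(0,1]$. There is a nonempty open set of potentials in $\Ca$ whose unique maximising measure is non-atomic.
\end{proposition}

\begin{proof}
We use the following standard facts \cite[Chapters II and VI]{MelStr}. Let $K$ be the closure of the critical orbit. The ergodic measures are $\delta_0$, one periodic measure $\mu_{O_n}$ of period $2^n$ for each $n\ge0$, and a non-atomic measure $\nu$ on $K$. Also $0\notin K$. For each $n$, $K$ is covered by $2^n$ disjoint closed intervals $I_{n,j}$ with endpoints in $K$, which are cyclically permuted by $f$. Each of them contains one point $p_{n,j}$ of $O_n$, and two intervals of level $n+1$ which are exchanged by $f^{2^n}$. By the real a priori bounds \cite[Section VI.2]{MelStr}, there is a constant $B$ such that the gap between these two intervals has length at least $|I_{n,j}|/B$, and $|Df^{2^n}|\le B$ on $I_{n,j}$.

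For $y\in K\cap I_{n,j}$ we therefore have
\[
|I_{n,j}|/B\le|f^{2^n}(y)-y|\le(B+1)|y-p_{n,j}| .
\]
So $|I_{n,j}|\le B(B+1)\,d(p_{n,j},K)$. Since $\nu(I_{n,j})=2^{-n}$, every $\theta\in\Ca$ satisfies
\[
\Big|\int\theta\,d\mu_{O_n}-\int\theta\,d\nu\Big|\le|\theta|_\alpha\,2^{-n}\sum_j|I_{n,j}|^\alpha\le B'|\theta|_\alpha\int d(\cdot,K)^\alpha\,d\mu_{O_n},
\]
with $B'$ independent of $n$. After increasing $B'$, the outer inequality also holds with $\delta_0$ in place of $\mu_{O_n}$. Hence $\nu$ is the unique maximising measure of $\theta-d(\cdot,K)^\alpha$ whenever $B'|\theta|_\alpha<1$.
\end{proof}


\section{Extensions and inverse branches}
\label{sec:extensions}

\subsection{Expanding measures}
\label{ssec:expanding}

Let $\tilde X$ be the compact space of full orbits $\tx=(x_j)_{j\in\Z}$ in $X$, and let $\tf$ be the shift. Each $\mu\in\M$ is the image under $\tx\mapsto x_0$ of a unique $\tf$-invariant probability measure $\tilde\mu$. This measure depends continuously on $\mu$, and is ergodic when $\mu$ is.

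For an integer $\ell\ge1$, let $\Lambda_\ell$ be the set of $\tx\in\tilde X$ such that $B=[x_0-\frac1\ell,x_0+\frac1\ell]$ is contained in $I$ and there are maps $\tau_n:B\to I$, with $\tau_0$ the identity, satisfying
\begin{equation}
\label{eq:branches}
f\circ\tau_n=\tau_{n-1},\qquad\tau_n(x_0)=x_{-n},\qquad\tau_n(B)\cap H=\emptyset,\qquad\Lip(\tau_n)\le\ell e^{-n/\ell}
\end{equation}
for all $n\ge1$. The sets $\Lambda_\ell$ increase with $\ell$. They are closed, by the Arzel\`a--Ascoli theorem and because $I\setminus H$ is closed. Each $\tau_n$ is continuous and injective, so $\tau_n(B)$ is an interval which has $x_{-n}$ in its interior and on which $f^n$ is injective.

\begin{definition}
An ergodic measure $\nu\in\M$ is \emph{expanding} if $\tnu(\bigcup_\ell\Lambda_\ell)>0$.
\end{definition}

If $\tx\in\Lambda_\ell$, then the maps $\tau_{n+1}\circ f$, restricted to a neighbourhood of $x_{-1}$ in $\tau_1(B)$, show that $\tf^{-1}(\tx)\in\Lambda_{\ell'}$ for some $\ell'$. By ergodicity,
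\begin{equation}
\label{eq:full}
\lim_{\ell\to\infty}\tnu(\Lambda_\ell)=1\quad\text{for every expanding }\nu .
\end{equation}

\subsection{The Hofbauer extension with cuts at the hole}

Let $f\in\F$, and let $\nu\in\M$ be ergodic and non-atomic. In this subsection we restrict $f$ to $J$. Following \cite{DemTod}, we cut at $\partial H$ as well as at $\Crit$. So the \emph{$1$-cylinders} are the components of $J\setminus\cut$, and the \emph{$n$-cylinders} are the nonempty sets $\bigcap_{j=0}^{n-1}f^{-j}(Z^{j})$, where the $Z^{j}$ are $1$-cylinders. These are open intervals on which $f^n$ is a diffeomorphism with nonpositive Schwarzian derivative. We write $Z_n[x]$ for the $n$-cylinder containing $x$; it is defined for $\nu$-almost every $x$. We will use two features of this choice of cuts:
\begin{itemize}
\item a $1$-cylinder which meets $X$ has closure disjoint from $H$;
\item for each $n$, at most $2\#\cut$ of the $n$-cylinders have an endpoint in $\cut$, wherever the cuts are placed.
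\end{itemize}

The \emph{Hofbauer extension} \cite{Hof} is the disjoint union of $J$ and the \emph{domains} $D=f^n(Z)$, where $Z$ is an $n$-cylinder, with the map $(x,D)\mapsto(f(x),f(D\cap Z_1[x]))$. If the orbit $\tx$ is started in the base $J$ at time $-n$, then at time $0$ it lies in the domain
\[
D_n(\tx)=f^n(Z_n[x_{-n}])\ni x_0 .
\]
We have $f(Z_{n+1}[x_{-n-1}])=Z_n[x_{-n}]\cap f(Z_1[x_{-n-1}])$. Therefore
\begin{equation}
\label{eq:nested}
D_{n+1}(\tx)\subset D_n(\tx),\ \text{ with equality unless $Z_{n+1}[x_{-n-1}]$ has an endpoint in $\cut$.}
\end{equation}

\begin{lemma}
\label{lem:shrink}
For $\nu$-almost every $x$, $|Z_n[x]|\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
The intervals $\bigcap_nZ_n[x]$ are pairwise disjoint or equal, and $f$ maps each of them monotonically into another. Only countably many are nondegenerate. Suppose that one of these, $W$, has positive measure. Then $f^p(W)\subset W$ for some $p\ge1$, and $f^{2p}$ is increasing on $W$. Almost every point of $W$ is recurrent for $f^{2p}$, and so is fixed by it. This is impossible, since $\nu$ is ergodic and non-atomic.
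\end{proof}

The next proposition adapts the lifting arguments of Hofbauer, Keller, Buzzi and Bruin \cite{Hof, Kel, HofKel, Buz, BruKel} to the enlarged set of cuts.

\begin{proposition}
\label{prop:hofbauer}
Let $f\in\F$, and let $\nu\in\M$ be ergodic and non-atomic. Then either $\nu$ is expanding, or $h(\nu)=0$ and $\nu\in V(c)$ for some $c\in(\Crit\cup\partial H)\cap X$. In the second case $\nu$ is exceptional.
\end{proposition}

\begin{proof}
Let $A_n$ be the set of $\tx$ for which $Z_n[x_{-n}]$ has an endpoint in $\cut$, and let $A=\limsup_nA_n$.

\medskip
\noindent
\emph{Case 1: $\tnu(A)>0$.} By Lemma~\ref{lem:shrink}, the $1$-cylinders form a generating partition for $\nu$. The Shannon--McMillan--Breiman theorem for $\tf^{-1}$ gives $-\frac1n\log\nu(Z_n[x_{-n}])\to h(\nu)$ almost everywhere. On the other hand,
\[
\tnu\big\{\tx\in A_n:\nu(Z_n[x_{-n}])\le e^{-nh(\nu)/2}\big\}\le2\#\cut\,e^{-nh(\nu)/2}.
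\]
If $h(\nu)>0$, the Borel--Cantelli lemma would give $\tnu(A)=0$. So $h(\nu)=0$.

Choose $\tx\in A$ whose backward Birkhoff averages converge to the integral for all continuous functions, and for the functions $x\mapsto|Z_m[x]|$, $m\ge1$. Let $c\in\cut$ be an endpoint of $Z_n[x_{-n}]$ for infinitely many $n$. For such $n$ and $0\le j<n$, the point $f^j(c)$ lies in the closure of $Z_{n-j}[x_{j-n}]$. Hence $c\in X$, and for each $m$,
\[
\frac1n\sum_{j=0}^{n-1}|f^j(c)-x_{j-n}|\le\frac mn+\frac1n\sum_{j=1}^n|Z_m[x_{-j}]| .
\]
The right side converges to $\int|Z_m[x]|\,d\nu(x)$, which tends to $0$ as $m\to\infty$. So $\nu\in V(c)$.

It remains to deal with the possibility that $c\in\partial J$. Let $n$ be as above, and write $Z=Z_{n+1}[x_{-n-1}]$, so that $f(Z)\subset Z_n[x_{-n}]$. If $Z$ had no endpoint in $\cut$, this inclusion would be an equality. Then $c$ would be the image of an interior point of a $1$-cylinder, which is impossible since $c\in\partial J$. So $Z$ has an endpoint in $\cut$. Repeating this argument, either $Z_n[x_{-n}]$ has an endpoint in $\Crit\cup\partial H$ for infinitely many $n$, or it has an endpoint in $\partial J$ for all large $n$. In the first event we can choose $c\in\Crit\cup\partial H$. In the second, for each $m$ the points $x_{-n}$ eventually lie in the two $m$-cylinders adjacent to $\partial J$, whose closures therefore have full measure. By Lemma~\ref{lem:shrink} this forces $\nu(\partial J)=1$, which is false.

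\medskip
\noindent
\emph{Case 2: $\tnu(A)=0$.} By \eqref{eq:nested}, for almost every $\tx$ the domains $D_n(\tx)$ are eventually equal to an open interval $D(\tx)\ni x_0$. In other words, $\nu$ lifts to the extension. Put $\rho(\tx)=\frac12d(x_0,\partial D(\tx))$, and let $\tau_n:D(\tx)\to Z_n[x_{-n}]$ be the inverse branch of $f^n$. Its image is disjoint from $H$. By the Koebe lemma \cite[Theorem IV.1.2]{MelStr}, there is a universal constant $K$ such that
\begin{equation}
\label{eq:koebe}
|D\tau_n(y)|\le K|D\tau_n(y')|\quad\text{for all }y,y'\in[x_0-\rho(\tx),x_0+\rho(\tx)] .
\end{equation}
In particular, $|Df^n(x_{-n})|^{-1}\le K|Z_n[x_{-n}]|/(2\rho(\tx))$.

We now trim the domains. Choose $\rho_0>0$ and $m\ge1$ such that
\[
Y=\{\tx:\rho(\tx)\ge\rho_0\text{ and }|Z_m[x_0]|\le\rho_0/K\}
\]
has positive measure. If $\tf^i(\tx)$ and $\tf^j(\tx)$ belong to $Y$ and $j-i\ge m$, then $|Df^{j-i}(x_i)|\ge2$. Applying this to every $m$th visit of a typical orbit to $Y$ gives $\lambda(\nu)\ge\tnu(Y)\log2/m>0$. By \eqref{eq:koebe} and Birkhoff's theorem, for almost every $\tx$ the Lipschitz constant of $\tau_n$ on $[x_0-\rho(\tx),x_0+\rho(\tx)]$ is $O(e^{-n\lambda(\nu)/2})$. So $\tx\in\Lambda_\ell$ for large $\ell$, and $\nu$ is expanding.
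\end{proof}

\subsection{Measures with positive exponent}

For smooth maps we also need the standard construction of local unstable manifolds, as in \cite{Led}. We give the proof in order to keep track of the hole.

\begin{proposition}
\label{prop:pesin}
Let $f:I\to I$ be $C^2$, and let $\nu\in\M$ be ergodic and non-atomic with $\lambda(\nu)>0$. Then $\nu$ is expanding, or $\nu\in V(z)$ for some $z\in\partial H\cap X$.
\end{proposition}

\begin{proof}
Extend $f$ to a $C^2$ map of $\R$ with $|D^2f|\le K$. Take a $\tnu$-typical orbit $\tx$, and put $a_n=|Df(x_{-n})|$ and $A_n=a_1\cdots a_n$, with $A_0=1$. Then $\frac1n\log A_n\to\lambda(\nu)$, and so $\frac1n\log a_n\to0$. Hence we can choose $\rho>0$ so that the numbers $\epsilon_n=2K\rho/(a_nA_n)$ have sum at most $\frac12$. Then $\pi_n=\prod_{j\le n}(1-\epsilon_j)\ge\frac12$.

Let $B=[x_0-\rho,x_0+\rho]$. We construct inverse branches $\tau_n:B\to\R$ along $\tx$ with $\Lip(\tau_n)\le(\pi_nA_n)^{-1}$, by induction. On the interval $U$ of radius $2\rho/A_n$ about $x_{-n}$ we have $|Df|\ge a_n(1-\epsilon_n)$. So $f(U)$ contains the interval about $x_{-n+1}$ of radius
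\[
2\rho(1-\epsilon_n)/A_{n-1}\ge\rho/(\pi_{n-1}A_{n-1}),
\]
and therefore contains $\tau_{n-1}(B)$. We set $\tau_n=(f|_U)^{-1}\circ\tau_{n-1}$.

Since $|\tau_n(B)|\to0$ and $x_{-n}$ returns infinitely often to a compact subset of $(0,1)$, we have $\tau_n(B)\subset I$ for infinitely many $n$. As $f(I)\subset I$, this holds for all $n$.

Suppose that some $z\in\partial H$ lies in $\tau_n(B)$ for infinitely many $n$. Then $z\in X$, because $X$ is closed. For these $n$ we have $|f^j(z)-x_{j-n}|\le2\rho/A_{n-j}$ for $0\le j<n$, so $\nu\in V(z)$. Otherwise, since no $x_{-n}$ belongs to $\partial H$, we can decrease $\rho$ so that no $\tau_n(B)$ meets $\partial H$. Then no $\tau_n(B)$ meets $H$, and $\tx\in\Lambda_\ell$ for large $\ell$.
\end{proof}


\section{An energy perturbation of the potential}
\label{sec:energy}

In this section and in Sections~\ref{ssec:entropy}--\ref{ssec:final step} we use only that $f$ is Lipschitz and has finitely many laps. We fix $\alpha\in(0,1]$.

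\subsection{Quadratically exposed measures}

For a finite signed measure $\sigma$ on $I$ with $\sigma(I)=0$, define
\[
\E(\sigma)=-\iint|x-y|^\alpha\,d\sigma(x)\,d\sigma(y).
\]
By scaling, $|t|^\alpha=c_\alpha\int_\R(1-\cos t\xi)|\xi|^{-1-\alpha}\,d\xi$ for a constant $c_\alpha>0$. Writing $\hat\sigma(\xi)=\int e^{-i\xi x}d\sigma(x)$, we obtain the classical formula (see \cite{Sch})
\[
\E(\sigma)=c_\alpha\int_\R|\hat\sigma(\xi)|^2|\xi|^{-1-\alpha}\,d\xi .
\]
In particular $\E(\sigma)>0$ if $\sigma\ne0$. Since $\sin^2(t/2)\le|t|^{1-\alpha}$, Plancherel's theorem gives, for all $r>0$,
\begin{equation}
\label{eq:plancherel}
\int_\R\sigma([z,z+r])^2\,dz=\frac2\pi\int_\R|\hat\sigma(\xi)|^2\,\frac{\sin^2(r\xi/2)}{\xi^2}\,d\xi\le\frac{2}{\pi c_\alpha}\,r^{1-\alpha}\,\E(\sigma).
\end{equation}

\begin{definition}
A measure $\nu\in\M$ is \emph{quadratically exposed} by $\psi\in\Ca$ if, for some $\ve>0$,
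\begin{equation}
\label{eq:exposed}
\int\psi\,d\nu-\int\psi\,d\mu\ge\ve\,\E(\mu-\nu)\quad\text{for all }\mu\in\M .
\end{equation}
\end{definition}

In this case $\nu$ is the unique maximising measure of $\psi$, and so is ergodic. The next lemma is a form of the farthest point argument in Hilbert space \cite{Ede}.

\begin{lemma}
\label{lem:dense}
The potentials which quadratically expose some measure are dense in $\Ca$.
\end{lemma}

\begin{proof}
Given $\phi\in\Ca$ and $\ve>0$, let $\nu$ maximise the continuous functional
\[
G(\mu)=\int\phi\,d\mu-\ve\iint|x-y|^\alpha\,d\mu(x)\,d\mu(y)
\]
on $\M$. Put $\psi(x)=\phi(x)-2\ve\int|x-y|^\alpha\,d\nu(y)$, so that $\|\psi-\phi\|_\alpha\le4\ve$. Expanding the quadratic term about $\nu$ gives
\[
0\ge G(\mu)-G(\nu)=\int\psi\,d\mu-\int\psi\,d\nu+\ve\,\E(\mu-\nu).\qedhere
\]
\end{proof}

The following is the central result of the paper.

\begin{theorem}
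\label{thm:key}
A measure which is quadratically exposed and expanding is periodic.
\end{theorem}

We argue by contradiction. \emph{Until the end of Section~\ref{ssec:final step}, $\nu$ is a non-atomic expanding measure which satisfies \eqref{eq:exposed}.} Adding a constant to $\psi$, we assume that $\int\psi\,d\nu=0$. Then
\begin{equation}
\label{eq:nonpositive}
S_T\psi(y)\le0\quad\text{whenever }y\in X\text{ and }f^T(y)=y .
\end{equation}
Using \eqref{eq:full}, we fix $\ell$ with $\tnu(\Lambda_\ell)>1-10^{-4}$, and then $n_0$ with $\ell e^{-n_0/\ell}\le\frac12$. Constants denoted by $C$ depend only on $\ell$, $\alpha$, $\psi$ and $\ve$.

\subsection{Closing loops}

A \emph{segment} is a pair $(\tx,T)$ with $T\ge n_0$ and $\tf^T(\tx)\in\Lambda_\ell$. We say that it runs from $x_0$ to $x_T$. For $\delta>0$, a \emph{$\delta$-chain} consists of $m\in\{1,2\}$ segments $(\tx^i,T_i)$, indexed by $i\in\Z/m\Z$, such that $|x^i_{T_i}-x^{i+1}_0|\le\delta$ for each $i$. Its \emph{length} is $T=\sum_iT_i$.

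\begin{lemma}
\label{lem:closing}
If $\delta\le\frac1{2\ell}$, then for each $\delta$-chain of length $T$ there is $y\in X$ with $f^T(y)=y$ and
\[
\Big|S_T\psi(y)-\sum_iS_{T_i}\psi(x^i_0)\Big|\le C\delta^\alpha .
\]
\end{lemma}

\begin{proof}
Let $B_i$ be the closed interval of radius $2\delta$ about $x^i_{T_i}$, and let $\tau^i_n$ be the inverse branches \eqref{eq:branches} associated with $\tf^{T_i}(\tx^i)$. Since $T_i\ge n_0$, the set $\tau^i_{T_i}(B_i)$ lies within distance $\delta$ of $x^i_0$, and so is contained in $B_{i-1}$. The composition of these maps around the cycle has a fixed point. This gives points $y_i\in B_i$ with $\tau^i_{T_i}(y_i)=y_{i-1}$. The points $\tau^i_n(y_i)$, for $1\le n\le T_i$, make up a closed orbit of length $T$ which avoids $H$. Finally, $|\tau^i_n(y_i)-x^i_{T_i-n}|\le2\delta\ell e^{-n/\ell}$, and we sum the $\alpha$th powers of these bounds.
\end{proof}

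Atkinson's theorem \cite{Atk} states that the Birkhoff sums of an integrable function of mean zero over an ergodic automorphism of a non-atomic probability space are recurrent. That is, for every measurable set $A$ and $\gamma>0$, almost every point of $A$ returns to $A$ at infinitely many times at which its Birkhoff sum has modulus less than $\gamma$. Apply this to the sets $\Lambda_\ell\cap\{x_0\in U\}$, where $U$ has rational endpoints. We obtain a set $\Gamma\subset\Lambda_\ell$ with $\tnu(\Gamma)=\tnu(\Lambda_\ell)$ such that, for all $\tx\in\Gamma$ and $\gamma>0$, there are arbitrarily large $N$ with
\begin{equation}
\label{eq:atkinson}
\tf^N(\tx)\in\Lambda_\ell,\qquad|x_N-x_0|<\gamma,\qquad|S_N\psi(x_0)|<\gamma .
\end{equation}
A \emph{$\delta$-loop} is a $\delta$-chain with $\delta\le\frac1{4\ell}$ and $\tx^i\in\Gamma$ for each $i$. The next lemma takes the place of a sub-action.

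\begin{lemma}
\label{lem:loop}
For each $\delta$-loop of length $T$ there is a periodic orbit $O\subset X$, of period dividing $T$, such that $T\,\E(\mu_O-\nu)\le C\delta^\alpha$.
\end{lemma}

\begin{proof}
For each $i$, choose $N_i\ge T_i+n_0$ satisfying \eqref{eq:atkinson} for $\tx^i$ with $\gamma=\delta$. The complementary segment $(\tf^{T_i}(\tx^i),N_i-T_i)$ starts at $x^i_{T_i}$. It ends within $\delta$ of $x^i_0$, and so within $2\delta$ of $x^{i-1}_{T_{i-1}}$. Thus the complementary segments form a $2\delta$-chain. By Lemma~\ref{lem:closing} and \eqref{eq:nonpositive},
\[
\sum_i\big(S_{N_i}\psi(x^i_0)-S_{T_i}\psi(x^i_0)\big)\le C\delta^\alpha .
\]
As $|S_{N_i}\psi(x^i_0)|<\delta\le\delta^\alpha$, it follows that $\sum_iS_{T_i}\psi(x^i_0)\ge-C\delta^\alpha$. Now apply Lemma~\ref{lem:closing} to the original loop. The resulting orbit $O$ satisfies $T\int\psi\,d\mu_O\ge-C\delta^\alpha$, and \eqref{eq:exposed} gives the result.
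\end{proof}

\subsection{The measure of a random interval}

For $r>0$, define a function $Y_r$ and a probability measure $\PP_r$ on $\R$ by
\[
Y_r(z)=\nu([z,z+r]),\qquad d\PP_r(z)=r^{-1}Y_r(z)\,dz .
\]
Equivalently, $\PP_r$ is the law of $z=x-Ur$, where $x$ has law $\nu$ and $U$ is independent and uniform on $[0,1]$. Write $m_r(x)=\nu([x-r,x+r])$. In this description,
\begin{equation}
\label{eq:sandwich}
Y_r\le m_r(x),\qquad\text{and}\qquad Y_r\ge m_{\zeta r}(x)\ \text{ if }\zeta\le U\le1-\zeta .
\end{equation}
A loop of length $T$ forces $TY_r$ to be close to $1$, unless it is nearly $2$ or larger.

\begin{proposition}
\label{prop:quantised}
There is $M\ge2$ such that, if there is a $\delta$-loop of length $T$, then for all $r\ge M\delta$,
\[
\PP_r\big(TY_r<1.99\ \text{ and }\ |TY_r-1|>0.01\big)\le0.01 .
\]
In particular, $\PP_r(TY_r\ge0.99)\ge0.99$.
\end{proposition}

\begin{proof}
Let $O$ be given by Lemma~\ref{lem:loop}, and put $W(z)=\mu_O([z,z+r])$. By \eqref{eq:plancherel},
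\[
\Delta:=\frac Tr\int(W-Y_r)^2\,dz\le C(\delta/r)^\alpha\le CM^{-\alpha}.
\]
The set $N=\{W>0\}$ has Lebesgue measure at most $Tr$, and $\int_NW\,dz=r$. By the Cauchy--Schwarz inequality,
\[
\PP_r(N)\ge1-\frac1r\int_N|W-Y_r|\,dz\ge1-\sqrt\Delta .
\]
Let $A$ be the event in the statement. On $N$ the function $TW$ takes positive integer values. So on $A\cap N$ we have $|W-Y_r|\ge0.01/T$, and therefore $Y_r\le2/T\le2\cdot10^4\,T(W-Y_r)^2$. Hence
\[
\PP_r(A)\le\sqrt\Delta+2\cdot10^4\Delta ,
\]
which is at most $0.01$ if $M$ is large.
\end{proof}


\section{Periodicity and proof of Theorem~\ref{thm:main}}
\label{sec:periodic}

We apply Proposition~\ref{prop:quantised} twice. Loops with two segments show that $\nu$ has zero entropy, which implies that the law of $Y_r$ varies slowly with $r$. Loops with one segment then give a contradiction.

\subsection{Zero entropy}
\label{ssec:entropy}

The counting in the next lemma is a measure-theoretic version of an argument of Bressaud and Quas \cite{BreQua}. The idea of using short loops to force zero entropy is due to Morris \cite{Mor}.

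\begin{lemma}
\label{lem:short}
Let $\zeta>0$ and $\delta_n=e^{-(n-1)/\ell}$. For all large $n$, there is a $\delta_n$-loop of length at most $2n\lceil e^{5\zeta n}\rceil$.
\end{lemma}

\begin{proof}
Let $\Q$ be a finite partition of $I$ into intervals of length less than $1/\ell$, each contained in a lap. Let $\Q_n(x)$ be the element of $\bigvee_{j=0}^{n-1}f^{-j}\Q$ containing $x$, and let $h$ be the entropy of $\nu$ with respect to $\Q$.

We first claim that
\begin{equation}
\label{eq:same word}
\tf^{n-1}(\tx)\in\Lambda_\ell\ \text{ and }\ y\in\Q_n(x_0)\quad\Longrightarrow\quad|y-x_0|\le\delta_n .
\end{equation}
Let $\tau_j:B\to I$ be the inverse branches associated with $\tf^{n-1}(\tx)$, and put $y'=f^{n-1}(y)\in B$. For $1\le j<n$, the point $x_{n-1-j}$ is interior to $\tau_j(B)$. So it lies in exactly one lap, and this lap contains both $\tau_j(B)$ and $f^{n-1-j}(y)$. By induction $f^{n-1-j}(y)=\tau_j(y')$, and \eqref{eq:same word} follows from \eqref{eq:branches}.

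Put $p=\lceil e^{5\zeta n}\rceil$, and associate with $\tx$ the sequence $W_i=\Q_n(x_{in})$, $0\le i<p$. Call the index $i$ \emph{good} if $\tf^{in}(\tx)\in\Gamma$ and $\tf^{(i+1)n-1}(\tx)\in\Lambda_\ell$. By Markov's inequality, at least $p/2$ indices are good with probability greater than $0.9$. By the $L^1$ Shannon--McMillan theorem, the inequalities
\begin{equation}
\label{eq:SMB}
\prod_{i=0}^{p-1}\nu(W_i)\ge e^{-pn(h+\zeta)},\qquad\nu(\Q_{pn}(x_0))\le e^{-pn(h-\zeta)}
\end{equation}
hold with probability tending to $1$ as $n\to\infty$. So for large $n$ there are a set $S\subset\{0,\dots,p-1\}$ with $\#S\ge p/2$, and a set $\Omega$ of orbits with $\tnu(\Omega)\ge2^{-p-1}$, on which \eqref{eq:SMB} holds and $S$ is the set of good indices. Let $\mathcal W$ be the set of sequences $(W_i)$ arising from $\Omega$. The second inequality in \eqref{eq:SMB} gives $\#\mathcal W\ge2^{-p-1}e^{pn(h-\zeta)}$.

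Permute the entries with indices in $S$ in all possible ways, in all the sequences of $\mathcal W$. This preserves the weight $\prod_i\nu(W_i)$, and the total weight of all sequences is $1$. If the resulting sequences were all distinct, then
\[
1\ge(\#S)!\;\#\mathcal W\;e^{-pn(h+\zeta)}\ge\Big(\frac p{2e}\Big)^{p/2}2^{-p-1}e^{-2pn\zeta}.
\]
This implies $p\le32e\cdot e^{4\zeta n}$, which is false for large $n$.

Hence there are $\tx,\tx'\in\Omega$, with sequences $(W_i)$ and $(W'_i)$, and a permutation $\pi$ of $S$ other than the identity, such that $W'_{\pi(i)}=W_i$ for all $i\in S$. Choose $i<j$ in $S$ with $\pi(j)<\pi(i)$. By \eqref{eq:same word},
\[
|x_{jn}-x'_{\pi(j)n}|\le\delta_n\quad\text{and}\quad|x'_{\pi(i)n}-x_{in}|\le\delta_n .
\]
So for large $n$, the segment of $\tx$ from time $in$ to time $jn$ and the segment of $\tx'$ from time $\pi(j)n$ to time $\pi(i)n$ form the required loop.
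\end{proof}

\begin{lemma}
\label{lem:zero}
The measure $\nu$ has zero entropy.
\end{lemma}

\begin{proof}
Let $\zeta>0$, let $T_n$ be the length of the loop from Lemma~\ref{lem:short}, and put $r_n=M\delta_n$. By Proposition~\ref{prop:quantised} and \eqref{eq:sandwich}, the set of $x$ with $m_{r_n}(x)\ge0.99/T_n$ has measure at least $0.99$. So on a set of positive measure this inequality holds for infinitely many $n$.

Put $k_n=\lfloor n/(2\ell\log L)\rfloor$, so that $r_nL^{k_n}\to0$. For each $\gamma>0$ and large $n$, the Bowen ball
\[
B_{k_n}(x,\gamma)=\{y\in I:|f^j(y)-f^j(x)|<\gamma\text{ for }0\le j<k_n\}
\]
contains $[x-r_n,x+r_n]\cap I$. The Brin--Katok theorem \cite{BriKat} states that, for almost every $x$,
\[
h(\nu)=\lim_{\gamma\to0}\liminf_{k\to\infty}-\frac1k\log\nu(B_k(x,\gamma)).
\]
Hence $h(\nu)\le\limsup_nk_n^{-1}\log T_n\le10\zeta\ell\log L$. Since $\zeta$ was arbitrary, $h(\nu)=0$.
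\end{proof}

\subsection{Slow variation}

\begin{lemma}
\label{lem:slow}
For each $R\ge1$, all sufficiently small $r>0$ satisfy
\[
\PP_{r/R}(Y_{r/R}\ge0.99u)\ge\PP_r(Y_r\ge u)-0.01\quad\text{for all }u>0 .
\]
\end{lemma}

\begin{proof}
Put $\zeta=1/400$. Choose $\ell'$ with $\tnu(\Lambda_{\ell'})>1-\zeta$, and then $k\ge1$ with $\ell'e^{-k/\ell'}\le\zeta/R$. A transformation of zero entropy is invertible modulo null sets \cite[Corollary 4.14.3]{Wal}. So there is a Borel map $g$ with $g(x_0)=x_{-k}$ for $\tnu$-almost every $\tx$. It preserves $\nu$, and $f^k\circ g$ is the identity almost everywhere.

Let $\tx\in\Lambda_{\ell'}$ be typical, with inverse branches $\tau_n:B\to I$, and let $Z$ be the lap of $f^k$ containing $\tau_k(B)$. Then $x_0\in g^{-1}(Z)$. For almost every $y\in g^{-1}(Z)\cap B$, the points $g(y)$ and $\tau_k(y)$ are preimages of $y$ in the same lap, so they coincide. For $r\le1/\ell'$ we deduce that
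\[
m_{\zeta r/R}(x_{-k})=\nu\big\{y:|g(y)-x_{-k}|\le\zeta r/R\big\}\ge\nu\big(g^{-1}(Z)\cap[x_0-r,x_0+r]\big).
\]
Now apply the Lebesgue density theorem for $\nu$ to the finitely many sets $g^{-1}(Z)$. For all small $r$, we obtain $m_{\zeta r/R}(x_{-k})\ge0.99\,m_r(x_0)$ outside a set of $\tnu$-measure at most $2\zeta$. Both $x_{-k}$ and $x_0$ have law $\nu$, so
\[
\nu\{m_{\zeta r/R}\ge0.99u\}\ge\nu\{m_r\ge u\}-2\zeta\quad\text{for all }u>0.
\]
By \eqref{eq:sandwich}, passing to $Y_{r/R}$ and $Y_r$ costs at most a further $2\zeta$.
\end{proof}

\subsection{Final step of the proof of Theorem~\ref{thm:key}}
\label{ssec:final step}

For each $r>0$, choose $q(r)$ such that
\[
\PP_r(Y_r\ge q(r))\ge\tfrac14\quad\text{and}\quad\PP_r(Y_r\le q(r))\ge\tfrac34 .
\]
Then $q(r)>0$, and $q(r)\to0$ as $r\to0$ because $\nu$ is non-atomic. Since periodic points have measure zero, there is $\gamma>0$ such that
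\[
\Gamma'=\{\tx\in\Gamma:|x_j-x_0|>\gamma\text{ for }1\le j<n_0\}
\]
has measure greater than $1-10^{-4}$. Let $M$ be as in Proposition~\ref{prop:quantised}. Fix $r_0\le\min\{\gamma,\frac1{4\ell}\}$ so small that Lemma~\ref{lem:slow} applies to all $r\le r_0$, both with $R=M$ and with $R=2$.

\medskip
\noindent
\emph{Step 1: for each $r\le r_0$ there is an $(r/M)$-loop of length $T(r)\le1/(0.98\,q(r))$.}

Put $s=r/M$. By Lemma~\ref{lem:slow}, $\PP_s(Y_s\ge0.99\,q(r))\ge0.24$. The function
\[
b(z)=\tnu\{\tx\notin\Gamma':x_0\in[z,z+s]\}/Y_s(z)
\]
has $\PP_s$-expectation $1-\tnu(\Gamma')<10^{-4}$, so $\PP_s(b>0.01)\le0.01$. Hence there is $z$ such that $A=\{\tx\in\Gamma':x_0\in[z,z+s]\}$ has measure at least $0.98\,q(r)$. The sets $\tf^{-j}(A)$, for $0\le j\le1/\tnu(A)$, have total measure greater than $1$. So there are $\tx\in A$ and $1\le T\le1/\tnu(A)$ with $\tf^T(\tx)\in A$. Since $|x_T-x_0|\le s\le\gamma$, we have $T\ge n_0$, and $(\tx,T)$ is an $s$-loop.

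\medskip
\noindent
\emph{Step 2: the law of $Y_r$ is concentrated near $q(r)$.}

By Step 1 and Proposition~\ref{prop:quantised}, $\PP_r(Y_r\ge0.99/T(r))\ge0.99$. Comparing this with the definition of $q(r)$ and the bound on $T(r)$, we find that for all $r\le r_0$,
\begin{gather}
0.99\le T(r)q(r)\le1.03,\label{eq:Tq}\\
\PP_r\big(Y_r\ge0.97\,q(r)\big)\ge0.99,\qquad\PP_r\big(0.97\,q(r)\le Y_r\le q(r)\big)\ge0.74 .\label{eq:concentrated}
\end{gather}
If $2r\le r_0$, then \eqref{eq:concentrated} at scale $2r$ and Lemma~\ref{lem:slow} give $\PP_r(Y_r\ge0.96\,q(2r))\ge0.98$. This event meets $\{Y_r\le q(r)\}$, so
\begin{equation}
\label{eq:q slow}
q(2r)\le1.05\,q(r).
\end{equation}

\medskip
\noindent
\emph{Step 3: a scale at which $TY$ is not near an integer.}

Take $r=2^{-k}r_0$ and $T=T(r)$, with $k$ so large that $Tq(r_0)>1.5$. This is possible by \eqref{eq:Tq}, because $q(r)\to0$. Let $r'$ be the first of the scales $r,2r,4r,\dots,r_0$ at which $Tq(r')>1.5$. By \eqref{eq:Tq} we have $r'>r$, so \eqref{eq:q slow} gives $Tq(r')\le1.575$. By \eqref{eq:concentrated} at scale $r'$,
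\[
\PP_{r'}(1.45\le TY_{r'}\le1.575)\ge0.74 .
\]
But there is an $(r/M)$-loop of length $T$, and $r'\ge r$. So this probability is at most $0.01$ by Proposition~\ref{prop:quantised}. This contradiction proves Theorem~\ref{thm:key}.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
\label{ssec:main proof}

We need the following well-known fact \cite{YuaHun, BocZha}.

\begin{lemma}
\label{lem:lock}
If $\mu_O$ is maximising for $\psi\in\Ca$, then $\psi-t\,d(\cdot,O)^\alpha$ is locked for every $t>0$.
\end{lemma}

\begin{proof}
Let $T$ be the period of $O$. For $\theta\in\Ca$, put $\bar\theta=\frac1TS_T\theta-\int\theta\,d\mu_O$. This function vanishes on $O$, so
\begin{equation}
\label{eq:average}
|\bar\theta|\le L^T|\theta|_\alpha\,d(\cdot,O)^\alpha,\qquad\text{while}\qquad\int\bar\theta\,d\mu=\int\theta\,d\mu-\int\theta\,d\mu_O\quad\text{for }\mu\in\M .
\end{equation}
Hence $\mu_O$ is the unique maximising measure of $\psi-t\,d(\cdot,O)^\alpha+\theta$ whenever $L^T|\theta|_\alpha<t$.
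\end{proof}

\begin{proposition}
\label{prop:baire}
Let $f$ be Lipschitz with finitely many laps, and let $H$ be a hole. There is a residual set $\mathcal R\subset\Ca$ such that every $\phi\in\mathcal R$ with a periodic or expanding maximising measure is locked.
\end{proposition}

\begin{proof}
Let $\mathcal U$ be the open set of locked potentials. For $\ell\ge1$, let $\mathcal A_\ell$ be the set of potentials which have a maximising measure $\mu$ with
\[
\tilde\mu\big(\Lambda_\ell\cup\{\tx:x_\ell=x_0\}\big)\ge\tfrac12 .
\]
The set in brackets is closed, and limits of maximising measures of converging potentials are maximising. So $\mathcal A_\ell$ is closed. By \eqref{eq:full}, every potential with a periodic or expanding maximising measure lies in some $\mathcal A_\ell$.

By Lemma~\ref{lem:dense}, any nonempty open subset of $\Ca$ contained in $\mathcal A_\ell$ contains a potential $\psi$ which quadratically exposes a measure $\nu$. As $\nu$ is the only maximising measure of $\psi$, it is ergodic, and is periodic or expanding. By Theorem~\ref{thm:key} it is periodic. By Lemma~\ref{lem:lock}, our open set meets $\mathcal U$. Thus the closed set $\mathcal A_\ell\setminus\mathcal U$ has empty interior, and we take $\mathcal R$ to be the complement of $\bigcup_\ell(\mathcal A_\ell\setminus\mathcal U)$.
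\end{proof}

Now suppose that $\phi\in\mathcal R$ is not locked. Then its ergodic maximising measures are non-atomic and not expanding. Parts (a) and (b) of Theorem~\ref{thm:main} follow from Propositions~\ref{prop:hofbauer} and \ref{prop:pesin} respectively.\qed

\medskip
Under the hypotheses of Theorem~\ref{thm:TCE}, Proposition~\ref{prop:pesin} shows that every ergodic measure is periodic or expanding. So Proposition~\ref{prop:baire} also proves the assertion of that theorem about $\Ca$.

\subsection{Continuously differentiable potentials}
\label{ssec:C1}

The next lemma completes the proofs of Theorems~\ref{thm:CE} and \ref{thm:TCE}. For uniformly hyperbolic maps, the passage from Lipschitz to $C^1$ potentials was made in \cite{HLMXZ}.

\begin{lemma}
Suppose that $f$ is $C^1$ and has no periodic orbit with multiplier $\pm1$. If TPO holds in $C^{0,1}$, then it holds in $C^1$.
\end{lemma}

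\begin{proof}
Let $\phi\in C^1$ and $t>0$. Choose $\psi\in C^{0,1}$ with $\|\psi-\phi\|_1<t$ which has a maximising periodic orbit $O$, of period $T$. Write $d=d(\cdot,O)$ and $\psi'=\psi-td$. Then
\begin{equation}
\label{eq:margin}
\int\psi'\,d\mu\le\int\psi'\,d\mu_O-t\int d\;d\mu\quad\text{for all }\mu\in\M .
\end{equation}

Since $|Df^T|\ne1$ on $O$, there are $b,\rho>0$ such that, on $\{d<\rho\}$, the function $g=\sqrt d\circ f^T-\sqrt d$ does not change sign and satisfies $|g|\ge b\sqrt d$. For $\mu\in\M$ we have $\int g\,d\mu=0$. As $|g|\le1$, it follows that $b\int_{\{d<\rho\}}\sqrt d\,d\mu\le\mu\{d\ge\rho\}$. So there is $K$, independent of $\mu$, such that $\int\sqrt d\,d\mu\le K\int d\;d\mu$.

Suppose that $|\theta|_1\le5t$ and $|\theta|_\infty\le s$. The function $\bar\theta$ in \eqref{eq:average} satisfies
\[
|\bar\theta|\le\min\{2s,\,5tL^Td\}\le(10stL^T)^{1/2}\sqrt d .
\]
Fix $s\in(0,t)$ with $K(10stL^T)^{1/2}<t$. By \eqref{eq:average} and \eqref{eq:margin}, $\mu_O$ is the unique maximising measure of $\psi'+\theta$ for every such $\theta$.Mollifying $\psi'-\phi$, we find $\chi\in C^1$ with $|D\chi|_\infty\le2t$ and $|\chi-(\psi'-\phi)|_\infty\le s/2$. Every potential within $C^1$ distance $s/2$ of $\phi+\chi$ has the form $\psi'+\theta$ with $\theta$ as above. So $\phi+\chi$ is locked in $C^1$. Since $|\chi|_\infty+|D\chi|_\infty\le5t$ and $t$ was arbitrary, the lemma follows.
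\end{proof}


\end{document}
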